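\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\bad}{bad}

\title{Metrical Task Systems and Talagrand's Functional of Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The randomized competitive ratio of metrical task systems on $n$ points ranges
from order $\log n$ to order $\log^2 n$, depending on the metric. We express it
through Talagrand's $\gamma_2$ functional of the set of walks in the space. For
polynomial aspect ratio, the formula is an upper bound in every metric and is
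tight in every tree, planar, minor-free or doubling metric, up to factors of
$(\log\log n)^{O(1)}$.
\end{abstract}

\section{Introduction}

In a metrical task system (MTS) \cite{BLS92}, a server occupies a point of an
$n$-point metric space. Tasks arrive one at a time, each assigning a nonnegative
cost to every point. On seeing a task the server may move. It pays the distance
moved and then the cost of its position. The deterministic competitive ratio is
$2n-1$ in every space \cite{BLS92}.

The \emph{randomized} ratio was long believed to be $\Theta(\log n)$ in every
space, as it is in the uniform one. General upper bounds come from embedding the
space into hierarchically well-separated trees (HSTs) \cite{Bar96,FRT04} and
combining algorithms for subtrees \cite{BBBT97,Sei99}. Fiat and Mendel
\cite{FM03} obtained $O(\log n\log\log n)$ on HSTs in this way. They pointed out
that getting below $\log^2 n$ on other spaces seems to require more than a black
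box use of the embedding. Bubeck, Cohen, Lee and Lee \cite{BCLL21} reached
$O(\log n)$ on HSTs and $O(\log^2 n)$ in general; see also \cite{CL22}. Bubeck,
Coester and Rabani \cite{BCR23} then proved that the ratio is $\Omega(\log n)$
in every space and $\Omega(\log^2 n)$ in some planar graphs. A matching
worst-case bound for the $k$-server problem was recently announced in
\cite{OAI26}.

These results identify the two extremes. They leave open the original question:
what is the competitive ratio of a \emph{given} space? In this paper we answer
it, up to factors polynomial in $\log\log n$, for the standard geometric
families.

Let $G$ be a graph, and let $R(G)$ be the randomized competitive ratio of MTS on
its vertices. Let $W_T$ be the set of walks of duration $T$ in $G$, with pauses
allowed. For two walks put $D(X,Y)=\int_0^T d(X(u),Y(u))\,du$. Our invariant is
\[
 \Gamma(G)=\limsup_{T\to\infty}\Bigl(\frac{\gamma_2(W_T,\sqrt D)}{T}\Bigr)^2 ,
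\]
where $\gamma_2$ is Talagrand's functional. Section~\ref{sec:prelim} gives the
full definitions, including the usual notion of an $\alpha$-decomposable metric.

\begin{theorem}\label{th:main}
Let $G$ be a connected graph with $n\ge2$ vertices, positive integer edge
lengths and diameter $\Phi$. Put $\Lambda=2+\log(n\Phi)$.
\begin{enumerate}
\item[(a)] $R(G)=O\bigl((\Gamma(G)+\Lambda)\log^2\Lambda\bigr)$.
\item[(b)] If the metric of $G$ is $\alpha$-decomposable, then
$\Gamma(G)=O\bigl(\alpha^4(R(G)+\Lambda)\log^6\Lambda\bigr)$.
\end{enumerate}
\end{theorem}

Every finite metric is within a factor of two of the metric of such a graph, with
$\Phi$ of the order of its aspect ratio. Since $R(G)=\Omega(\log n)$, we obtain
the following.

\begin{corollary}\label{cor:main}
If $G$ has diameter $n^{O(1)}$, and either excludes a fixed minor or has bounded
doubling dimension, then
\[ R(G)=(\Gamma(G)+\log n)\cdot(\log\log n)^{\pm O(1)} . \]
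\end{corollary}

The corollary covers all unweighted trees and planar graphs, and hence spaces at
both extremes. We give three applications. In these families the ratio is
essentially the square of a last passage constant in a Gaussian environment. It
can be approximated in quasi-polynomial time. Finally, on the Cayley graphs of
the Heisenberg groups over $\mathbb Z/m\mathbb Z$ it is $(\log n)^{7/4+o(1)}$.

The proof does not embed the space into trees. A recursion over scales measures
how many well-separated walks join two given points. When there are few, every
walk has short descriptions at all scales, and an online algorithm can hedge over
these descriptions. When there are many, random tasks delay one of the walks, and
the offline player follows that one.

Several ingredients have earlier sources. The recursion is a growth argument in
the style of Talagrand \cite{Tal14}, and its sums over scales resemble those of
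Jones \cite{Jon90}. Following a fixed route at a pace set by the accumulated cost
comes from \cite{BLS92}. Exponential weights were applied to MTS in \cite{BB00},
and were arranged along a chaining hierarchy in online learning; see
\cite{CGGG17}. Charging a combining algorithm with the online costs of its
components is the idea of \cite{FM03}. The lower bound extends the race between
two roads in \cite{BCR23} to arbitrary overlapping families of roads. Its analysis
is a Bayesian form of Sudakov's inequality, related to \cite{Zad26}. A
metric-by-metric characterization is known for the different problem of bandit
regret with movement costs \cite{KLM17}.

\paragraph{Outline of the paper}
Section~\ref{sec:prelim} fixes definitions and cuts walks into pieces.
Section~\ref{sec:pack} introduces the recursion and relates it to $\Gamma$.
Section~\ref{sec:alg} contains the algorithm, and Section~\ref{sec:lower} the
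lower bound. The applications are in Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

Let $M$ be the vertex set of $G$. We assume that $G$ is simple and that every
edge is a shortest path. Regarding the edges as segments gives a geodesic space
$(\hat G,d)$ containing $M$. The ball $B(x,\rho)$ is the set of \emph{vertices}
within distance $\rho$ of $x$. Logarithms are natural, and all unspecified
constants are universal.

An online algorithm is $c$-competitive if on every fixed task sequence its
expected cost is at most $c$ times the optimal offline cost plus a constant.
$R=R(G)$ is the infimum of such $c$. We use the known bounds
$R=\Omega(\log n)$ \cite{BCR23} and $R=O(\log^2n)$ \cite{BCLL21}.

A \emph{walk} is a curve in $\hat G$ made of pauses at vertices and complete
traversals of edges at unit speed. If its pauses have integer lengths, it is a
sequence of \emph{steps}, each a traversal or a unit pause. $W_T$ is the finite
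set of these integral walks of duration $T$. By definition,
\[
 \gamma_2(W_T,\sqrt D)=\inf\ \max_{X\in W_T}\ \sum_{m\ge0}2^{m/2}\sqrt{D(X,W^m)} ,
\]
where the infimum is over nonempty sets $W^m\subseteq W_T$ with $|W^0|=1$ and
$|W^m|\le2^{2^m}$.

\begin{definition}
$M$ is \emph{$\alpha$-decomposable}, $\alpha\ge1$, if for every $\Delta>0$ there
is a random partition of $M$ into parts of diameter at most $\Delta$ such that
each ball $B(x,\Delta/\alpha)$ lies in one part with probability at least $1/2$.
\end{definition}

One may always take $\alpha=O(\log n)$ \cite{Bar96}. One may take $\alpha=O(1)$
for bounded doubling dimension \cite{GKL03} and for graphs excluding a fixed
minor \cite{KPR93}; in fact $\alpha=O(\log h)$ for $K_h$-minor-free graphs
\cite{CF25}.

\begin{lemma}\label{lem:bump}
If $M$ is $\alpha$-decomposable, then for every $\Delta>0$ there is a random
$1$-Lipschitz function $b_\Delta:\hat G\to[0,\Delta]$ with
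$\E(b_\Delta(x)-b_\Delta(y))^2\ge\Delta^2/(8\alpha^2)$ for all vertices with
$d(x,y)>\Delta$.
\end{lemma}
\begin{proof}
Toss a fair coin for every part $U$. On $U$ use either $0$ or
$\min\{\Delta,d(\cdot,M\setminus U)\}$, according to the coin. This function is
$1$-Lipschitz on $M$; extend it to $\hat G$. With probability at least $1/8$ it
vanishes at $y$ and is at least $\Delta/\alpha$ at $x$.
\end{proof}

\paragraph{Scales}
Throughout, $r\ge r_0$ is an integer parameter, where $r_0$ is a constant that is
large compared with all other constants. Let $\lambda$ be the least power of $4$
with $\lambda\ge r^3$, and put
\[
 K=\lambda^{13}=4^\kappa,\qquad t_k=4^k,\qquad \e_k=t_k/\lambda .
\]
Thus $\kappa=O(\log r)$. Let $J\ge1$ be minimal with $t_J\ge\Phi$, so that
$J\le\Lambda$.

We say that an object is \emph{described with $H$ nats} if it has probability at
least $e^{-H}$ under a distribution that depends only on previously described
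data.

For each $k$, scan the vertices in order of nonincreasing $|B(x,\e_k/2)|$. Keep a
vertex if its ball is disjoint from the balls already kept. Every vertex $x$ is
then within $\e_k$ of a kept vertex $x^{[k]}$ whose ball is at least as large.
Put
\[
 \mu_k(x)=\log\frac{|B(x,64t_k)|}{|B(x,\e_k/2)|} .
\]
Given a vertex $z$ within $30t_k$ of $x$, the vertex $x^{[k]}$ can be described
with $\mu_k(x)$ nats. To do so, give each kept $y\in B(z,31t_k)$ probability
$|B(y,\e_k/2)|/|B(z,32t_k)|$. By telescoping,
$\sum_k\mu_k(x)=O(\log n\log r)$.

\paragraph{Pieces}
Let $X\in W_T$. Write $\mu_i(u)$ for the sum of $\mu_i$ over the two ends of the
step in progress at time $u$. For each $0\le k\le J$ and each interval
$[jt_k,(j+1)t_k)\subseteq[0,T]$, choose a time $u$ in it that minimizes
$\sum_{i\le k}t_i\mu_i(u)$. \emph{Mark} the step in progress at $u$ with level
$k$. The \emph{pieces of level $k$} are the subwalks left after deleting all
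steps marked with a level at least $k$. A piece may be a single vertex, and all
pieces of level $0$ are. For a piece $P$ of level $k$, let $\mu(P)$ be the sum of
$\mu_k$ over its two ends.

\begin{lemma}\label{lem:pieces}
A piece $P$ of level $k$ lasts less than $2t_k$ and contains $O(t_k/t_i)$ pieces
of level $i\le k$. If $k\ge1$, then $P=P_1e_1P_2\cdots e_{m-1}P_m$, where
$m\le10$, the $e_l$ are steps, and the \emph{children} $P_l$ are pieces of level
$k-1$. Moreover,
\[
 \sum_{i\le k}\ \sum_{Q\subseteq P\text{ of level }i}t_i\,\mu(Q)=O(t_k\log n\log r).
\]
\end{lemma}
\begin{proof}
The first assertions follow by counting the intervals of each level that meet
$P$. In the sum, the two ends of $P$ contribute $O(t_k\log n)$. A step marked in
an interval $I$ of level $l<k$ contributes at most
$\sum_{i\le l}4^{i-l}\int_I\mu_i(u)\,du$, by the choice of the marked time. All
these intervals lie in one time window of length $O(t_k)$. Sum over $I$ and $l$,
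and use $\sum_i\mu_i(u)=O(\log n\log r)$.
\end{proof}

The algorithm will slow walks down. A \emph{stretched} piece is obtained by
joining stretched children with the steps $e_l$, and inserting pauses of arbitrary
real lengths next to these steps and at the end. We require that every stretched
piece of level $k$ lasts at most $5t_k$. Ordinary pieces count as stretched
pieces. A walk is extended beyond its duration by a final pause.

\section{Packings of Walks}\label{sec:pack}

Fix a second parameter $a\ge1$, and put $\varphi=a/r$.

A \emph{link} is a triple $(x,y,\tau)$, where $x,y\in M$ and $\tau\ge d(x,y)$ is a
positive integer. For $k\ge\kappa$, a \emph{type of level $k$} is such a triple in
which $\tau\le6t_k$ is a multiple of $\e_k$. The \emph{canonical walk} of a triple
is a fixed shortest path from $x$ to $y$, followed by a pause until time $\tau$.
For adjacent $x,y$ the fixed path is their edge.

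Let $c=(x,y,\tau)$ be a type of level $k\ge2\kappa$. A \emph{skeleton} of $c$ is a
sequence of at most $K^2$ \emph{items}, each a link or a type of level $k-\kappa$.
The items must join end to end, lead from $x$ to $y$, and have total duration
$\tau$. The \emph{trace} of a skeleton is the concatenation of their canonical
walks. The distance between two skeletons is the distance $D$ between their
traces.

\begin{definition}\label{def:V}
Types of level less than $2\kappa$ have \emph{value} $V(c)=0$. For a type $c$ of
level $k\ge2\kappa$ and a skeleton $z$ of $c$, let $\val(z)$ be the sum of the
values of the types in $z$. For integers $i$ and $j\ge0$, fix an inclusion-maximal
set $\A(c,i,j)$ of skeletons with $\val(z)\ge i\varphi t_k$ and pairwise distances
at least $j\varphi t_k^2$. Put
\[
 V(c)=\varphi t_k\cdot\max\{\,i+j-1:\ |\A(c,i,j)|\ge e^{aj}\,\}.
\]
\end{definition}

Choose a pair attaining the maximum, and write $\A(c)=\A(c,i,j)$ and
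$\beta=\beta(c)=j\varphi$. Then $\beta=0$ or $\beta\ge\varphi$, and for distinct
$z,z'\in\A(c)$,
\begin{equation}\label{eq:pack}
 |\A(c)|\ge e^{r\beta},\qquad D(z,z')\ge\beta t_k^2,\qquad
 V(c)\le\val(z)+(\beta-\varphi)t_k .
\end{equation}
The last inequality holds also when $\A(c)=\{z\}$. Let $V^*\ge1$ be minimal such
that $V(c)\le V^*t_k$ for all types of levels $k\le J$, and put
\[ S=V^*\log r+a . \]

\begin{theorem}\label{th:pack}
\begin{enumerate}
\item[(i)] There is a constant $C_*\ge1$ such that
$V(c)\le C_*t_k\sqrt{\Gamma/r}$ for every type $c$ of level $k$.
\item[(ii)] If $r\ge\Lambda$, then $\Gamma=O(rS^2)$.
\end{enumerate}
\end{theorem}

\subsection{Describing Pieces}

\begin{lemma}\label{lem:words}
Let $r\ge\Lambda$. To each stretched piece $P$ of level $k\le J$ one can assign a
walk $y_P$, called its \emph{word}, and a number $\omega(P)\ge t_k(\log r)/r$ with
the following properties. Words come from a finite set and last at most $6t_k$.
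\begin{enumerate}
\item[(a)] $y_P$ starts at $x^{[k]}$, where $x$ is the first vertex of $P$. Given
a vertex within $30t_k$ of all of $P$, the word can be described with
$O(r\omega(P)/t_k)$ nats.
\item[(b)] $\int_0^{7t_k}d(y_P(u),P(u))\,du=O(t_k\omega(P))$, and the final
vertices of $y_P$ and $P$ are within $O(\omega(P))$ of each other.
\item[(c)] $\sum_{Q\subseteq P}\omega(Q)=O(St_k)$, the sum being over pieces of
all levels at most $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
We define $y_P$ and a number $\beta_P$, and put
\[ \omega(P)=t_k\bigl(\beta_P+(\mu(P)+\log r)/r\bigr). \]
Let $P$ lead from $x$ to $x'$. If $k<2\kappa$, let $y_P$ be the constant walk at
$x^{[k]}$ and let $\beta_P=1$. Then (a) and (b) are clear.

For $k\ge\kappa$ we assign to $P$ a type $c(P)$ from $x^{[k]}$ to $x'^{[k]}$. If
$k<2\kappa$, its duration is the least multiple of $\e_k$ that exceeds the
duration of $P$ by more than $2\e_k$. If $k\ge2\kappa$, we first build a skeleton
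$z(P)$ as follows.
\begin{itemize}
\item Replace each piece $Q\subseteq P$ of level $k-\kappa$ by $c(Q)$, joined to
the ends of $Q$ by two links of duration $\e_{k-\kappa}$.
\item Keep the steps and pauses between these pieces as links, rounding their
durations up to integers.
\item Add links of duration $\e_k$ from $x^{[k]}$ and to $x'^{[k]}$, and a pause
that makes the total duration a multiple of $\e_k$.
\end{itemize}
Let $c(P)$ be the type of this skeleton, which has $O(K)$ items. Over the whole
recursion, each piece of level $i$ adds $O(\e_i)$ time. By
Lemma~\ref{lem:pieces}, the total added time is $O(J\e_k)$. Hence $c(P)$ is a
legal type, and the trace of $z(P)$ stays within
$O(J\e_k+t_{k-\kappa})\le t_k/r$ of $P$.

Write $c=c(P)$ and $z=z(P)$, and put
\[ i=\lfloor\val(z)/(\varphi t_k)\rfloor,\qquad j=V(c)/(\varphi t_k)-i+2 . \]
Since $\A(c,i,0)$ is nonempty, $j\ge1$. By the definition of $V$ we have
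$|\A(c,i,j)|<e^{aj}$. By maximality, some member of $\A(c,i,j)$ is within
$j\varphi t_k^2$ of $z$. Let $y_P$ be its trace, and let $\beta_P=j\varphi$. This
gives (b). To describe $y_P$, give the type $c$, the integer $j$ (which determines
$i$), and the member. This takes $\mu(P)+O(\log r)+O(aj)$ nats, which gives (a).

For (c), observe that
\[ \beta_Pt_k\le V(c(P))-\val(z(P))+3\varphi t_k . \]
When summed over the pieces in $P$ of level at least $2\kappa$, the values
telescope. Only those of the top $\kappa$ levels remain, and they total
$O(\kappa V^*t_k)$. The terms with $\varphi$ total $O(J\varphi t_k)=O(at_k)$. The
levels below $2\kappa$ contribute $O(\kappa t_k)$. By Lemma~\ref{lem:pieces} and
$r\ge\Lambda$, the remaining terms of $\omega$ total $O(t_k\log r)$.
\end{proof}

\begin{lemma}\label{lem:chain}
Suppose that for all large $T$, every $X\in W_T$ has a description in stages
$k=J,\dots,0$. Stage $k$ takes $H_k$ nats, and stages $J,\dots,k$ determine a
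curve $Y_k$ with $D(X,Y_k)=D_k$, where $D_0=0$. If $\sum_kt_kH_k\le HT$ and
$\sum_kD_k/t_k\le ET$ for all $X$, where $E\ge1$, then $\Gamma=O(HE)$.
\end{lemma}
\begin{proof}
Put $H_k'=\sum_{l\ge k}H_l$. At most $(J+1)e^{2^{m-1}}$ curves $Y_k$ occur with
$H_k'\le2^{m-1}$. This is at most $2^{2^m}$ once $m$ exceeds a bound depending
only on $J$. Replace each such curve by a nearest member of $W_T$, which at most
doubles its distance to any walk, and let $W^m$ consist of the results. With
$D_{J+1}=2t_JT$ we get
\[
 \sum_m2^{m/2}\sqrt{D(X,W^m)}=o(T)+O\Bigl(\sum_{k=0}^J\sqrt{H_k'D_{k+1}}\Bigr).
\]
Since $\sum_kt_kH_k'=O(HT)$, the Cauchy--Schwarz inequality bounds the last sum by
$O(T\sqrt{HE})$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:pack}}

\emph{Part (i).} Assume $k\ge2\kappa$. Expand $c$ into a random walk as follows.
Choose $z\in\A(c)$ uniformly, and expand its types independently in the same way.
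Links and types of level less than $2\kappa$ become canonical walks. Let $X$
consist of $N$ independent expansions, each followed by a return trip, padded to
duration $T=12Nt_k$. Let $\sigma_i$ be the expected sum of $\beta(c')$ over all
types $c'$ of level $i\ge2\kappa$ that are expanded. By \eqref{eq:pack},
$\sum_it_i\sigma_i\ge NV(c)$.

Let $\pi$ be any distribution on $W_T$. Put $\theta_i=t_i/(2\sqrt r)$ and
\[ F_i(X)=-\theta_i\log\sum_Y\pi(Y)\,e^{-D(X,Y)/\theta_i^2}. \]
Condition on the choices above level $i$, and fix $Y$. Consider a type $c'$ of
level $i$ with $\beta=\beta(c')>0$. Its expansion stays within $12t_{i-\kappa}$ of
the chosen trace, so their distance is at most $72t_i^2/K\le\beta t_i^2/4$. At
most one trace from $\A(c')$ is at distance less than $\beta t_i^2/2$ from the
corresponding part of $Y$. For every other choice, this time interval contributes
at least $r\beta$ to $D(X,Y)/\theta_i^2$. The intervals are disjoint, the choices
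are independent, and $r\beta\ge1$. Therefore
\[
 \E\,e^{-D(X,Y)/\theta_i^2}\le\prod_{c':\,\beta(c')>0}2e^{-r\beta(c')}
 \le\prod_{c'}e^{-r\beta(c')/4}.
\]
Jensen's inequality gives $\E F_i(X)\ge\sqrt r\,t_i\sigma_i/8$. Hence
$\E\sum_iF_i(X)\ge\sqrt r\,NV(c)/8$.

Now take sets $W^m$ as in the definition of $\gamma_2$. Let $\pi$ be the mixture
of their uniform distributions with weights $2^{-m-1}$. Write $D_m=D(X,W^m)$, so
that $F_i(X)\le\theta_i2^{m+1}+D_m/\theta_i$ for every $m$. For each $i$ use the
least $m$ with $D_m\le\theta_i^22^m$, which gives $F_i(X)\le3\theta_i2^m$. If
$m\ge1$, then $\theta_i^2<D_{m-1}/2^{m-1}$. As the $\theta_i$ are geometric, the
indices that use this $m$ contribute $O(2^{m/2}\sqrt{D_{m-1}})$. Those that use
$m=0$ contribute $O(t_k)$. Thus
$\sqrt r\,NV(c)=O(\gamma_2(W_T,\sqrt D)+t_k)$. Let $N\to\infty$.

\medskip
\emph{Part (ii).} We apply Lemma~\ref{lem:chain}. Stage $k$ describes the pieces
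of level $k$ and their words. It also gives their starting and ending times,
rounded to multiples of $\e_k$, relative to the parent (at level $J$, relative to
the preceding piece). Finally, it names each step between these pieces whose
duration is at least $t_k$, using $O(\log n)$ nats per step.

The curve $Y_k$ follows the words and the named steps. During any other step it
stays at the final vertex of the preceding word. Stage $0$ determines $X$, and we
take $Y_0=X$. Summing over the pieces $P$ of level $k$ and the steps $e$ of $X$,
whose durations we denote by $|e|$,
\[
 t_kH_k=O\Bigl(r\sum_P\omega(P)+\sum_{|e|\ge t_k}t_k\log n\Bigr),\qquad
 D_k=O\Bigl(t_k\sum_P\omega(P)+\sum_{|e|<t_k}|e|^2+\e_kT\Bigr).
\]
There are $O(1+T/t_J)$ pieces of level $J$, and $\sum_e|e|=T$. By
Lemma~\ref{lem:words}(c) we may take $H=O(rS)$ and $E=O(S)$. \qed

\section{Combining Algorithms Along Walks}\label{sec:alg}

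\begin{theorem}\label{th:alg}
Let $a=1$ and $r\ge\Lambda$, and suppose that $V^*\le C_*$. There are
$s=O(r\log^2r)$ and a randomized online algorithm with the following guarantee.
If an offline solution has service cost $c_1$ and movement cost $c_2$, then the
expected cost of the algorithm is $O(c_1+sc_2)$ plus an additive constant.
\end{theorem}

Theorem~\ref{th:main}(a) follows. If $\Gamma>\Lambda^2$, it is implied by
$R=O(\log^2n)$. Otherwise take $r=\lceil\max\{r_0,\Lambda,\Gamma\}\rceil$ and
apply Theorem~\ref{th:pack}(i).

\subsection{The Construction of the Algorithm}

Here $S=O(\log r)$. Let $A$ be a sufficiently large constant multiple of $S$, so
that $A\le r$. Put
\[ s=A^2r,\qquad \theta_k=At_k/s=t_k/(Ar). \]

We let each task accrue uniformly during a unit of real time. We maintain a
distribution on $M$, paying its expected service cost and the transportation cost
of its changes. This model suffices: for each task, an ordinary algorithm can
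simulate the unit of time and adopt a distribution from it whose expected service
cost is at most the average.

The algorithm is built from \emph{modules}. A running module has a distribution
and a continuous nondecreasing \emph{clock} that starts at $0$. A module is
specified by a \emph{label} $(y,\tau)$, where $y$ is a walk. It is
\emph{completed} when its clock reaches $\tau$.

A \emph{sitter} at a vertex $x$ stays at $x$. Its clock is the cost accrued at $x$
since it started, divided by $s$. The modules of level $0$ are the sitters with
labels $(x,1)$. A label of level $1\le k\le J$ consists of a word of level $k$ and
a multiple $\tau$ of $\e_k$ in $[3\theta_{k+1},6t_k]$. The \emph{root} has level
$J+1$, a constant word, and $\tau=6t_{J+1}$.

An \emph{option} $o$ of a module $(y,\tau)$ of level $k\ge1$ is a list of at most
ten labels of level $k-1$. They are separated by \emph{gaps}, whose durations are
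multiples of $\e_k$ in $[3\theta_k,3t_k]$, and the last is followed by an endless
gap. The option runs its entries one after another. A gap is run by a sitter at
the final vertex of the preceding word. A change of entry is a \emph{transition}.

The clock $u_o$ of the option is the total duration of its completed entries plus
the clock of its current entry. Let $y_o(u)$ be the word of the entry that is
current when $u_o=u$, evaluated at the clock of that entry. In a gap, $y_o(u)$ is
the sitter's vertex.

Describe the words in an option by Lemma~\ref{lem:words}(a), using the known
vertex $y(0)$. Describe the number of entries and their durations with $O(\log r)$
nats. After normalization this gives a distribution $\pi$ on a finite set of
options. Put $b_o=\log(1/\pi_o)$. All words used by the module and its descendants
lie in a set of diameter at most $C_2t_k$, for a constant $C_2\ge1$. Put
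$C_3=3C_2+2$, and define
\begin{align*}
 \delta_o&=2\theta_k(b_o+\log\lambda+1)+\frac{2}{At_k}\int_0^{7t_k}d(y_o(u),y(u))\,du,\\
 L_o(u)&=\min\{C_2t_k,\ d(y_o(u),y(u))+\delta_o\}+C_3t_k\,e^{-(u-u')/\theta_k},\\
 v_o&=u_o+\frac1{At_k}\int_0^{u_o}L_o(u)\,du .
\end{align*}
Here $u'$ is the clock value at the latest transition. The exponential term is
absent before the first transition. The penalty $v_o-u_o$ will pay for switching
between options.

\medskip\noindent\textsc{Module $(y,\tau)$.}
Simulate all options. The clock $U$ of the module and the probability $p_o$ of
following option $o$ are
\[
 U=-\theta_k\log\sum_o\pi_oe^{-v_o/\theta_k},\qquad p_o=\pi_oe^{(U-v_o)/\theta_k}.
\]

\noindent\textsc{The algorithm.}
Run the root until it is completed, and then start it again. Each run is a
\emph{phase}.

\medskip
Since $A$ is large, $du_o\le dv_o\le2\,du_o$. Also $dU=\sum_op_o\,dv_o$ and
$U\le v_o+\theta_kb_o$. An option has fewer than twenty transitions, so
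integrating $L_o$ gives
\begin{equation}\label{eq:delta}
 v_o-u_o+\theta_k(b_o+\log\lambda)\le\delta_o\qquad\text{whenever }u_o\le7t_k .
\end{equation}
Call $o$ \emph{ahead} if $p_o<\pi_o/\lambda$. If $o$ is not ahead, then
$u_o\le v_o\le U+\theta_k\log\lambda\le7t_k$, so \eqref{eq:delta} gives
$|U-u_o|\le\delta_o$. Since $y$ is $1$-Lipschitz,
\begin{equation}\label{eq:link}
 d(y_o(u_o),y(U))\le L_o(u_o)+C_2t_k\cdot\mathbf 1[o\text{ is ahead}] .
\end{equation}

\subsection{Proof of Theorem~\ref{th:alg}}

The theorem follows by summing the next two lemmas over the phases.

\begin{lemma}\label{lem:phase}
The expected cost of a phase is $O(st_J)$.
\end{lemma}
\begin{proof}
The running modules form a tree whose leaves are sitters. Let $\bar p_o$ be the
product of the probabilities on the path from the root through option $o$. In
each term below, $k$ is the level of the module that owns $o$. Put
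\[ \Xi=\sum_o\int\bar p_oL_o\,\frac{du_o}{\theta_k}. \]
Expanding $dU=\sum_o p_o\,dv_o$ down the tree shows that the service cost plus
$\Xi$ equals $s$ times the clock of the root. Both are therefore $O(st_J)$.

The increment $d\log\bar p_o$ is the sum of $(dU-dv)/\theta$ over the modules and
options on the path. The term $dU/\theta_i$ of a module of level $i$ dominates the
term $dv/\theta_{i+1}$ of the option that runs it, because $dv\le2\,dU$. Hence
\begin{equation}\label{eq:leave}
 (d\bar p_o)_-\le\bar p_o\,dv_o/\theta_k\le2\bar p_o\,du_o/\theta_k .
\end{equation}

We next bound
\[
 F=\sum_o\int L_o\,|d\bar p_o|+\sum_{\text{transitions}}\bar p_ot_k ,
\]
using the potential $\Psi=\sum_o\bar p_oL_o$, summed over the running options.
It always satisfies $0\le\Psi=O(t_J)$. Between transitions we have
$dL_o\ge-L_o\,du_o/\theta_k$, since $d(y_o(u),y(u))$ is $2$-Lipschitz and
$\delta_o\ge2\theta_k$. By \eqref{eq:leave},
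\[
 \sum_oL_o|d\bar p_o|=d\Psi+2\sum_oL_o(d\bar p_o)_--\sum_o\bar p_o\,dL_o
 \le d\Psi+5\,d\Xi .
\]
At a transition of $o$, the options below the completed entry disappear. They
contributed at most $\bar p_o(C_2+C_3)t_k/3$ to $\Psi$. Every entry lasts at least
$3\theta_k$, so $\Psi$ jumps upward by at least
\[
 \bar p_ot_k\bigl(C_3(1-e^{-3})-C_2-(C_2+C_3)/3\bigr)\ge\bar p_ot_k .
\]
Integration gives $F\le5\Xi+O(t_J)=O(st_J)$.

Place each module at the point $y(U)$, and move probability along the edges of the
tree. A transition costs $O(\bar p_ot_k)$, and starting the phase costs at most
$\Phi$. By \eqref{eq:link}, the movement cost is $O(F+t_J)$ plus the sum of the
terms $C_2t_k\int_{\text{ahead}}|d\bar p_o|$.

To bound these terms, fix a module that is reached with probability $\bar p$.
While $o$ is ahead, $\bar p_o$ equals $\bar p\min\{p_o,\pi_o/\lambda\}$. The
latter quantity increases at rate at most
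$(\pi_o/\lambda)((d\bar p)_++\bar p\,dU/\theta_k)$. Its total variation is at most
its initial value plus twice its total increase. So this module contributes
\[
 O(t_k/\lambda)\Bigl(\bar p_{\text{initial}}+\int(d\bar p)_++\int\bar p\,\frac{dU}{\theta_k}\Bigr).
\]
We sum the three terms over all modules.
\begin{itemize}
\item The first terms total $O(F+t_J)$. At each level, the modules started by a
transition of $o$ have total probability at most $\bar p_o$.
\item The second terms total $O(F)$, since $t_k/\lambda\le\theta_{k+1}\le L_{o'}$
for the option $o'$ that runs the module.
\item The third terms total $O(Jt_J/r)=O(t_J)$. Indeed,
$t_k/(\lambda\theta_k)\le1/r$, and at each level $\sum\bar p\,dU$ is at most the
increment of the root's clock.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:opt}
If an offline solution has service cost $c_1$ and movement cost $c_2$ during a
completed phase, then $2c_1/s+c_2\ge t_J$.
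\end{lemma}
\begin{proof}
Suppose not. Record the offline solution as an integral walk that moves along
shortest paths and takes a unit pause whenever another $s/2$ of service cost has
accrued. The walk lasts less than $t_J$, so it is a single piece of level $J$. The
pieces of level $0$ correspond to consecutive real time intervals, possibly of
length zero. In each of them the offline solution stays at one vertex and pays
less than $s$.

From the bottom up, we assign to each piece $P$ a stretched copy $P^\circ$ and a
label $(y_{P^\circ},\tau_P)$. We write $P^*$ for $P^\circ$ extended by a pause to
duration $\tau_P$. At level $0$, $P^\circ$ is the vertex itself and $\tau_P=1$.

For $P=P_1e_1\cdots P_m$ of level $k\ge1$, form $P^\circ$ by joining
$P_1^*,\dots,P_m^*$ with the steps $e_l$. Pad each step with a pause, up to the
next legal gap duration. The labels of the children and these gaps form an option
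$o$ for a module with word $y_{P^\circ}$. Let $\tau_P$ be the least legal duration
that exceeds the duration of $P^\circ$ by more than $\delta_o$.

We must check that $P^\circ$ lasts at most $5t_k$ and that such a
$\tau_P\le6t_k$ exists. Put
\[ \Omega_P=\omega(P^\circ)+\sum_l\omega(P_l^\circ)+\sum_l|e_l| . \]
Lemma~\ref{lem:words}(a) gives $b_o=O(r\Omega_P/t_k)$. Comparing both curves with
$P^\circ$ and using Lemma~\ref{lem:words}(b) gives
$\int_0^{7t_k}d(y_o,y_{P^\circ})=O(t_k\Omega_P)$. Thus $\delta_o=O(\Omega_P/A)$.
The padding of the gaps and the final pause therefore add $O(\Omega_P/A)$ time.

Now argue by induction on $k$. The original steps and the unit pauses of level $0$
take at most $4t_k$. Each step occurs as an $e_l$ for only one piece. By
Lemma~\ref{lem:words}(c) applied to the children, the other pauses within
$P^\circ$ take $O(St_k/A+\theta_k+\e_k)\le t_k$. So $P^\circ$ is a legal stretched
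piece. Applying Lemma~\ref{lem:words}(c) to it gives $\delta_o\le t_k/2$, and
$\tau_P\le6t_k$ exists.

Let $I_P$ be the real time interval corresponding to $P$. We claim that a module
with the label of $P$, started no earlier than the beginning of $I_P$, is not
completed by the end of $I_P$. For level $0$ this holds because less than $s$
accrues at its vertex during $I_P$. For higher levels, apply the claim to the
children in order. At the end of $I_P$, option $o$ has not completed its last
label, so $u_o$ is at most the duration of $P^\circ$. By \eqref{eq:delta},
\[ U\le v_o+\theta_kb_o\le u_o+\delta_o<\tau_P . \]

Finally, consider the option of the root that consists of the label of the whole
walk. It has $\delta_o=O(St_J/A)\le t_J$. The same argument shows that the root's
clock is at most $7t_J<6t_{J+1}$ at the end of the phase, a contradiction.
\end{proof}

\section{The Lower Bound}\label{sec:lower}

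\begin{theorem}\label{th:lower}
Let $M$ be $\alpha$-decomposable, and let $r\ge8R$. There is
$a=O(\alpha^2\log r)$ for which $V^*=O(\alpha^2\log^2r)$.
\end{theorem}

To deduce Theorem~\ref{th:main}(b), take
$r=\lceil\max\{r_0,\Lambda,8R\}\rceil=O(\Lambda^2)$. Then
$S=O(\alpha^2\log^3r)$, and Theorem~\ref{th:pack}(ii) applies.

\subsection{The Construction of the Task Sequence}

Put $h_k=t_k/\lambda^2$. The \emph{noise} of level $k$ is the following random
function. Choose $\Delta$ uniformly among the powers of two in $[\e_k,16t_k]$, and
draw $b=b_\Delta$ from Lemma~\ref{lem:bump}. Independently of $b$, let $\zeta$ be
$1$ with probability $h_k/\Delta$ and $0$ otherwise. Put
$\xi=(\zeta-h_k/\Delta)\,b$. Then $\xi$ is $1$-Lipschitz, and
\begin{equation}\label{eq:noise1}
 \E\xi(x)=0,\qquad -h_k\le\xi(x)\le16t_k,\qquad \E\xi(x)^2\le16t_kh_k .
\end{equation}
For vertices with $d(x,y)\le16t_k$ we also have
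\begin{equation}\label{eq:noise2}
 \E(\xi(x)-\xi(y))^2\ge h_k\,(d(x,y)-\e_k)/A_0,\qquad 1\le A_0=O(\alpha^2\log r).
\end{equation}
To see this, consider only the scale with $\Delta<d(x,y)\le2\Delta$.

A \emph{round} of level $k\ge\kappa$ has a $1$-Lipschitz \emph{profile}
$\psi:\hat G\to[0,h_k]$. If $k<2\kappa$, the round is the single task $\psi|_M$.
Otherwise, draw the noise with $b$ replaced by
$\min\{b,d(\cdot,\{\psi<h_k\})\}$, and put $\psi^+=\psi+\xi\ge0$. Then go through
the multiples $\sigma$ of $h_{k-\kappa}$ in $[0,17t_k)$ in \emph{decreasing}
order. For each, play a round of level $k-\kappa$, with fresh randomness and
profile $\min\{(\psi^+-\sigma)_+,h_{k-\kappa}\}$. We call it the \emph{slab} at
height $\sigma$. A round is \emph{full} if $\psi\equiv h_k$.

These profiles are $1$-Lipschitz by the following observation. If $f$ and $g$ are
$1$-Lipschitz on $\hat G$ and $f$ is constant on $\{g\ne0\}$, then $f+g$ is
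$1$-Lipschitz. Indeed, at almost every point of an edge one of the two derivatives
vanishes.

Two more facts follow by induction. The expected sum of the tasks of a round at a
vertex $x$ is $\psi(x)$. For fixed random choices, the tasks at $x$ depend only on
the values of $\psi$ within distance $17t_k$ of $x$.

\begin{lemma}\label{lem:online}
Every online algorithm pays at least $h_k$ in expectation for a full round of
level $k$.
\end{lemma}
\begin{proof}
We prove a stronger claim. Let $f$ be $1$-Lipschitz and constant on $\{\psi>0\}$.
If the algorithm starts a round with profile $\psi$ at $x$ and ends it at $x'$,
then
\[ \E[\text{cost}+f(x')]\ge f(x)+\psi(x). \]
For a single task this holds because $f+\psi$ is $1$-Lipschitz. Otherwise, reveal
$\psi^+$ to the algorithm. The function $f+\min\{\psi^+,\sigma\}$ is $1$-Lipschitz
and constant on $\{\psi^+>\sigma\}$. Apply the claim with this function to the
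slab at height $\sigma$. The inequalities telescope to
$\E[\text{cost}+f(x')\mid\psi^+]\ge f(x)+\psi^+(x)$. Finally,
$\E\psi^+(x)=\psi(x)$.
\end{proof}

\subsection{Offline Schedules}

\begin{definition}
A \emph{schedule} for a type $c=(x,y,\tau)$ of level $k$ consists of a stopping
time $N$ for a sequence of independent full rounds of level $k$, and an offline
solution for the first $N$ rounds. The solution may use independent randomness. It
must lead from $x$ to $y$ and stay within $7t_k$ of $x$. We require
\begin{equation}\label{eq:sched}
 \E[Nh_k]\ge r\tau,\qquad \E(Nh_k-r\tau)^2\le1200\,t_k(r\tau+t_k).
\end{equation}
The \emph{rate} $q(c)$ is the infimum of the expected cost of a schedule, divided
by $\tau$.
\end{definition}

Consider offline solutions for one full round of level $k$ that start and end at
$x$ and stay within $t_k$ of $x$. Let $w_k(x)$ be $r/h_k$ times the infimum of
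their expected costs. For a type $c=(x,y,\tau)$ of level $k$, put
\[ p(c)=\min\{w_k(x'):x'\in B(x,\tau)\}. \]
We ignore the arbitrarily small errors caused by infima that are not attained.

Staying put gives $w_k(x)\le r$. Playing many full rounds and applying
Lemma~\ref{lem:online} gives $w_k(x)\ge r/R\ge8$. One schedule for $c$ is to go to
the best vertex $x'$, spend $r\tau/h_k$ rounds there, and go to $y$. Hence
\begin{equation}\label{eq:cap}
 8\le p(c)\le r,\qquad q(c)\le p(c)+3 .
\end{equation}

In the rest of this section $k\ge2\kappa$. We write $t=t_k$, $h=h_k$,
$t'=t_{k-\kappa}$ and $h'=h_{k-\kappa}$.

\begin{lemma}\label{lem:round}
Fix the noise $\xi$ of a full round of level $k$. Consider a route that starts at
$x$ and consists of schedules for types of level $k-\kappa$, together with jumps of
total length $L$. Suppose that the total duration of these types is within $6t'$
of $(h+\xi(x))/r$. Then the round can be served along this route at an expected
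cost of at most $2L+O(t/\lambda^4)$ plus the sum of the expected costs of the
schedules.
\end{lemma}
\begin{proof}
Put $\rho=t/\lambda^4$. Stay at $x$ during all slabs whose top is above
$\psi^+(x)-L-2\rho$. The expected cost of this is at most $L+O(\rho)$.

Then run the schedules in order, making the jumps between them. Feed each schedule
the full rounds that have the same random choices as the next unused slabs. If the
slabs run out, supply fictitious independent rounds, whose tasks need not be paid
for. Let the $l$th schedule have duration $\tau_l$ and use $N_l$ rounds.
\emph{Abort} if a partial sum of the variables $N_lh'-r\tau_l$ falls below
$-\rho$.

Suppose that we have not aborted after $l$ schedules. The next one starts at a
vertex $x'$ with $d(x,x')\le L+\sum_{i\le l}\tau_i$. The top of its first slab is
at most
\[ \psi^+(x)-L-\rho-r\sum_{i\le l}\tau_i\le\psi^+(x')-\rho . \]
Since $\rho\ge24t'$, all its slabs have profile $h'$ within distance $24t'$ of
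$x'$. So they agree with the full rounds at every vertex that the schedule visits.

After the last schedule, or after aborting, stay put until the round ends and then
jump to the end of the route. Jumping over a schedule costs no more than its
expected cost. If we did not abort, the remaining slabs have total height
$O(\rho+rt')=O(\rho)$. If we aborted, their total height is $O(t)$.

The variables $N_lh'-r\tau_l$ are independent and have nonnegative means. By
\eqref{eq:sched} and $\tau_l\ge t'/\lambda$, their variances total
$O(\lambda t't)=O(t^2/\lambda^{12})$. By Kolmogorov's maximal inequality we abort
with probability $O(\lambda^{-4})$.
\end{proof}

Apply the lemma to repetitions of a single closed schedule at $x$, and average
over $\xi$. This gives
\begin{equation}\label{eq:wait}
 w_k(x)\le w_{k-\kappa}(x)+1/\lambda,\qquad w_k(x)\le q(c')+1+1/\lambda
\end{equation}
for every type $c'$ of level $k-\kappa$ that starts at $x$. For the second bound,
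close the schedule of $c'$ by a return trip. Consequently, every type $c'$ in a
skeleton of $c$ satisfies
\begin{equation}\label{eq:child}
 p(c')\ge p(c)-1/\lambda,\qquad q(c')\ge p(c)-2 .
\end{equation}

The next lemma turns a packing into a saving for the offline player. Fix a type
$c=(x,y,\tau)$ of level $k$, and write $p=p(c)$ and $\beta=\beta(c)$. Call an item
\emph{good} if it is a type of rate at most $3p$, and \emph{bad} otherwise. For a
skeleton $z$, let $\bad(z)$ be the total duration of its bad items. Put
\[ m(z)=3p\cdot\bad(z)+\sum_{c'\text{ good}}q(c')\,\tau(c'), \]
where $\tau(c')$ is the duration of $c'$.

\begin{lemma}\label{lem:race}
There is $A=O(A_0)$ such that
\[ q(c)\,\tau\le\max_{z\in\A(c)}m(z)-p\beta t/A+O(pt/r). \]
\end{lemma}
\begin{proof}
If $\beta>0$, then $\beta t^2\le2\tau^2$ by \eqref{eq:pack}, so
$\beta t\le12\tau$. If some $z$ has $m(z)\ge2p\tau$, then \eqref{eq:cap} gives
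$q(c)\tau\le m(z)-p\tau/2$, and we are done. So assume that every $z\in\A(c)$ has
a good item of rate less than $2p$.

\medskip
\emph{Plans.} The \emph{plan} of $z$ lists its good items in order. The item of
least rate is repeated in place until the extra copies last at least $\bad(z)$.
After this main part, the last good item is repeated forever. Consecutive items
are joined by jumps, which take no plan time. Let $X_z(u)$ be the first vertex of
the item in progress at plan time $u$. Writing $z(\cdot)$ for the trace, we have
\begin{equation}\label{eq:plan}
 d(X_z(u),z(u'))\le|u-u'|+\bad(z)+O(t')\qquad(u\ge0,\ 0\le u'\le\tau).
\end{equation}

Suppose that we start at $x$, execute the items that end by plan time $u$, and
then jump to $y$. Count all jumps between items twice, as in
Lemma~\ref{lem:round}. The expected cost is at most
\begin{equation}\label{eq:plancost}
 m(z)-\tfrac p2\bad(z)-\tfrac p2(\tau-u)+4p\,(u-\tau)_++O(pt').
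\end{equation}
Indeed, the jumps of the main part have length at most $2\bad(z)+6t'$, and the
extra copies have rate less than $2p$. As $p\ge8$, the main part costs at most
$m(z)-\frac p2\bad(z)+O(pt')$. By \eqref{eq:child}, jumping over an item saves at
least $p-3\ge p/2$ per unit of its duration. Continuing past the main part costs
at most $3p+2$ per unit.

\medskip
\emph{The race.} Let $\A$ be a nonempty subset of $\A(c)$, chosen below. Let
$\xi_i$ be the noise of the $i$th full round. Each $z\in\A$ advances along its
plan according to the amount of cost at its own position:
\[
 u_z(0)=0,\qquad x_z^i=X_z(u_z(i-1)),\qquad u_z(i)=u_z(i-1)+(h+\xi_i(x_z^i))/r .
\]
Let $\nu(0)$ be the uniform distribution on $\A$, and put $\eta=1/(34t)$. Define
\[
 \bar\xi_i=\sum_z\nu_z(i-1)\,\xi_i(x_z^i),\qquad Y_z^i=\xi_i(x_z^i)-\bar\xi_i,\qquad
 \nu_z(i)=\nu_z(i-1)(1-\eta Y_z^i).
\]
By \eqref{eq:noise1}, $|\eta Y_z^i|\le1/2$ and $\nu$ is a martingale of
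probability distributions. Put $\bar u(i)=\sum_{l\le i}(h+\bar\xi_l)/r$, and let
$N$ be the first $i$ with $\bar u(i)\ge\tau$. The overshoot $r(\bar u(N)-\tau)$ is
at most $17t$. Optional stopping gives
\[
 r\tau\le\E[Nh]\le r\tau+17t,\qquad
 \E\Bigl(\sum_{i\le N}\bar\xi_i\Bigr)^2\le16t\,\E[Nh] ,
\]
so $N$ satisfies \eqref{eq:sched}.

The offline player draws $Z$ from $\nu(N)$ and follows the plan of $Z$. In round
$i$ it executes the items that end in $(u_Z(i-1),u_Z(i)]$, using
Lemma~\ref{lem:round}. This is valid because $N$ and $Z$ are independent of the
randomness below level $k$. The errors of that lemma total
$O(t\,\E N/\lambda^4)=O(t/r)$.

Put
\[
 \Sigma=\E\sum_{i\le N}\sum_z\nu_z(i-1)(Y_z^i)^2,\qquad
 \ell_i=r(\bar u(i)-u_Z(i))=-\sum_{l\le i}Y_Z^l .
\]
Given the first $i\le N$ noises, $Z$ has distribution $\nu(i)$. So given $Z$ and
the earlier noises, $\xi_i$ has density $1-\eta Y_Z^i\le3/2$ with respect to its
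original law. Under that law each $Y_z^i$ has mean zero. It follows that the lag
$\ell$, stopped at $N$, is the sum of two processes. One is nondecreasing with
expected final value $\eta\Sigma$. The other is a martingale with second moment at
most $3\Sigma/2$. Hence
\[
 \E\ell_N=\eta\Sigma,\qquad \E(-\ell_N)_+\le2\sqrt\Sigma,\qquad
 \E\max_{i\le N}|\ell_i|\le\eta\Sigma+3\sqrt\Sigma .
\]
Substitute $u=u_Z(N)$ in \eqref{eq:plancost}, and use
$8\sqrt\Sigma\le\eta\Sigma/4+O(t)$. This yields
\begin{equation}\label{eq:race}
 q(c)\,\tau\le\E\bigl[m(Z)-\tfrac p2\bad(Z)\bigr]-\frac{p\eta\Sigma}{4r}+O(pt/r).
\end{equation}

Let $c_0>0$ be a small constant. If $r\beta\le1/c_0$, then \eqref{eq:race} with
any $\A$ proves the lemma. If some $z$ has $\bad(z)\ge c_0\beta t$, then
\eqref{eq:race} with $\A=\{z\}$ proves it. Otherwise take $\A=\A(c)$. It suffices
to show that
\begin{equation}\label{eq:sigma}
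 \Sigma\ge c_0\,r\beta t^2/A_0 .
\end{equation}

\medskip
\emph{Decoding.} Suppose that \eqref{eq:sigma} fails. We show that $Z$ can then be
recovered from the noises, although they carry little information about it. Given
the noises, draw $Z_i$ from $\nu(i-1)$, independently of $Z$. Define
$\hat X(u)=x^i_{Z_i}$ for $\bar u(i-1)\le u<\bar u(i)$. By \eqref{eq:plan}, the
distance on $[0,\tau]$ between $\hat X$ and the trace of $Z$ is at most
\[
 \sum_{i\le N}\frac{h+\bar\xi_i}{r}\,d(x^i_{Z_i},x^i_Z)
 +\tau\Bigl(\frac{\max_i|\ell_i|+17t}{r}+\bad(Z)+O(t')\Bigr).
\]
Since $\nu(i)\le\frac32\nu(i-1)$, the expectation of the first term is at most
\[
 \frac3{2r}\,\E\sum_{i\le N}h\sum_{z,z'}\nu_z(i-1)\nu_{z'}(i-1)\,d(x_z^i,x_{z'}^i)
 \le\frac3{2r}\bigl(2A_0\Sigma+\e_k\E[Nh]\bigr).
\]
Here we used \eqref{eq:noise2} and the fact that a variance is half the mean
squared difference of two independent samples. Recall that $r\beta>1/c_0$,
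$\bad(Z)<c_0\beta t$ and $\Sigma<c_0r\beta t^2/A_0$. So both terms have
expectation $O(c_0\beta t^2)$.

For small $c_0$, the distance is therefore less than $\beta t^2/2$ with
probability at least $3/4$. By \eqref{eq:pack}, in this event $Z$ is the unique
skeleton nearest to $\hat X$. As $Z$ is uniform on $\A$, Fano's inequality shows
that the mutual information between $Z$ and the noises is at least
$\frac34\log|\A|-\log2\ge r\beta/2$. On the other hand, this information equals
\[
 \E\sum_{i\le N}\sum_z\nu_z(i)\log\frac{\nu_z(i)}{\nu_z(i-1)}\le\eta^2\Sigma<c_0r\beta ,
\]
where we used $\log(1+x)\le x$. This contradiction proves \eqref{eq:sigma}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:lower}}

Let $A$ be as in Lemma~\ref{lem:race}, and let $a$ be a large constant multiple of
$A$. We prove by induction on the level that every type $c$ of duration $\tau$
satisfies
\begin{equation}\label{eq:ind}
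 V(c)\le A\tau\Bigl(3\log\frac{er}{p(c)}-\frac{q(c)}{p(c)}\Bigr).
\end{equation}
This gives $V^*=O(A\log r)$, as required. By \eqref{eq:cap} the right side is
nonnegative, so \eqref{eq:ind} holds below level $2\kappa$.

For the induction step write $p=p(c)$, and let $z\in\A(c)$ maximize $m(z)$. For
$p'\ge p$ and $q'\ge0$ we have
\[
 \frac{\min\{q',3p\}}p-\frac{q'}{p'}\le3\Bigl(1-\frac p{p'}\Bigr)\le3\log\frac{p'}p .
\]
By \eqref{eq:child} and the induction hypothesis, each type $c'$ in $z$ therefore
satisfies
\[
 V(c')\le A\tau(c')\Bigl(3\log\frac{er}p-\frac{\min\{q(c'),3p\}}p+O(1/\lambda)\Bigr).
\]
The same bound holds for a link, with value $0$ and with $3p$ in place of the
minimum. Summing over the items gives
\[ \val(z)\le A\bigl(3\tau\log(er/p)-m(z)/p+O(t/\lambda)\bigr). \]
Lemma~\ref{lem:race} gives $m(z)/p\ge q(c)\tau/p+\beta t/A-O(t/r)$. By
\eqref{eq:pack},
\[
 V(c)\le\val(z)+\beta t-\frac{at}r
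 \le A\tau\Bigl(3\log\frac{er}p-\frac{q(c)}p\Bigr)+O\Bigl(\frac{At}r\Bigr)-\frac{at}r .
\]
The choice of $a$ completes the induction. \qed

\section{Applications}\label{sec:app}

\subsection{A Gaussian Formula}

Let $G$ be unweighted and $\alpha$-decomposable. There is a centered Gaussian
vector $(g(x))_{x\in M}$ with
\[ \Omega(d(x,y)/\alpha^2)\le\E(g(x)-g(y))^2\le O(d(x,y)). \]
For instance, take the covariance $\sum_\Delta\E[b_\Delta(x)b_\Delta(y)]/\Delta$,
summed over the powers of two in $[1/2,\Phi]$. Let $g_0,g_1,\dots$ be independent
copies of any such vector, and put
\[
 \gamma=\limsup_{T\to\infty}\frac1T\,\E\max_{X\in W_T}\sum_{u=0}^Tg_u(X(u)).
\]

\begin{theorem}
$R(G)=(\gamma^2+\log n)\cdot(\alpha\log\Lambda)^{\pm O(1)}$.
\end{theorem}
\begin{proof}
In an unweighted graph, $D(X,Y)$ is within a constant factor of
$\sum_ud(X(u),Y(u))$. So the canonical metric of the Gaussian process is within a
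factor $O(\alpha)$ of $\sqrt D$. By the majorizing measure theorem
\cite[Theorem~2.4.1]{Tal14}, the expected maximum of a centered Gaussian process
is within a constant factor of $\gamma_2$ of its canonical metric. Apply
Theorem~\ref{th:main}.
\end{proof}

Maximization problems of this kind also govern the grid matching theorem of
Leighton and Shor \cite{LS89,Tal14}.

\subsection{Approximating the Competitive Ratio}

\begin{theorem}
For an $\alpha$-decomposable graph of diameter $n^{O(1)}$, the ratio $R(G)$ can be
approximated within a factor $(\alpha\log\Lambda)^{O(1)}$ in time
$\exp((\log n)^{O(1)})$.
\end{theorem}
\begin{proof}
Set $a=1$ and start with $r=\lceil\max\{r_0,\Lambda\}\rceil$. Double $r$ until
$V^*\le C_*$, and output $r$. By Theorem~\ref{th:pack}(i), the output is
$O(\Gamma+\Lambda)$. Theorem~\ref{th:main}(b) bounds this by
$O(\alpha^4R\log^6\Lambda)$. Conversely, $R=O(r\log^2r)$ by
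Theorem~\ref{th:alg}. We may assume $\alpha=O(\log n)$, so $r$ and $K$ are
polylogarithmic. There are $(n\Phi)^{O(K^2)}$ skeletons, and the maximal sets in
Definition~\ref{def:V} can be built greedily.
\end{proof}

\subsection{MTS on the Heisenberg Group}

\begin{theorem}
Let $G$ be the Cayley graph of the Heisenberg group over $\mathbb Z/m\mathbb Z$
with its two standard generators, so that $n=m^3$. Then
$R(G)=(\log n)^{7/4}(\log\log n)^{\pm O(1)}$.
\end{theorem}
\begin{proof}
We use standard facts about the real Heisenberg group $\mathbb H$; see
\cite{Mon02}. The integer group is a cocompact lattice in $\mathbb H$. Its word
metric is within constant factors of the Carnot--Carath\'eodory metric. A planar
curve has a unique horizontal lift of the same length from a given starting point.
Suppose that two curves are lifted from the same point. The distance between the
ends of the lifts is then of order $\rho+\sqrt{|\sigma|}$. Here $\rho$ is the
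planar distance between their ends, and $\sigma$ is the signed area enclosed by
the curves and the segment joining their ends.

The quotient map from the integer group to $G$ is $1$-Lipschitz, and is isometric
on balls of some radius $\Omega(\sqrt m)$. The graph $G$ has bounded doubling
dimension, and $J=\Theta(\log n)$. By Corollary~\ref{cor:main}, it suffices to
estimate $\Gamma$.

\medskip
\emph{Upper bound.} Lift a walk $X$ to $\mathbb H$, and assume that $t_J$ divides
$T$. For an interval $I=[jt_k,(j+1)t_k]$, let $\delta_It_k$ be the maximum
deviation on $I$ of the planar projection from its affine interpolation. Then
\[ \sum_I|I|\,\delta_I^2=O(T), \]
where the sum is over the intervals of all levels. This is the usual square
function estimate for Lipschitz functions. To verify it, let $f(I')$ be the
deviation at the midpoint of a dyadic interval $I'$. Orthogonality of the Haar
functions gives $\sum f(I')^2/|I'|\le T$. Moreover, $\delta_I|I|$ is at most the
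sum over $i$ of the largest $f(I')$ at depth $i$ in $I$. By Cauchy--Schwarz,
$|I|\delta_I^2=O(\sum_i2^{-i/2}\sum_{I'}f(I')^2/|I'|)$, where $I'$ ranges over
depth $i$ in $I$. Now sum over $I$.

At stage $k\ge1$, describe for each $I$ of level $k$ the starting point and the
planar displacement, both to precision $t_k/J^2$. By the doubling property this
takes $O(\log J)$ nats per interval. Let $Y_k$ follow the lifts of the described
chords, rounded to the lattice. By the area formula, its error on $I$ is
$O(t_k\sqrt{\delta_I}+t_k/J+1)$. Stage $0$ describes $X$ with $O(T)$ nats.
H\"older's inequality gives $\sum_I|I|\sqrt{\delta_I}=O(TJ^{3/4})$. So
Lemma~\ref{lem:chain} applies with $H=O(J\log J)$ and $E=O(J^{3/4})$, and
$\Gamma=O(J^{7/4}\log J)$. The loss of a square root at each scale is the
phenomenon behind the exponent $4$ in \cite{LiS16}.

\medskip
\emph{Lower bound.} Fix a small constant $v_0>0$. Put $\epsilon=v_0/(21\sqrt J)$,
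$a=1$ and $r=\lceil CJ^{1/4}\rceil$, for a large constant $C$. Consider a
horizontal segment of duration $t_k$, where $k\ge\kappa$ and $t_k$ is at most a
small multiple of $\sqrt m$. Suppose that its planar velocity $v$ satisfies
$v_0\le|v|\le2v_0$. Rounding its ends to the lattice gives a type of level $k$ and
duration $t_k$.

Let $e$ be a unit normal to $v$. Let $\chi$ take the values $1,-1,-1,1$ on the
four quarters of the time interval. For $j=1,\dots,21$, replace the velocity by
$v+j\epsilon\chi e$. This changes neither the planar displacement nor the enclosed
area, so all $21$ lifts have the same ends. During the middle half of the
interval, any two of the curves enclose an area of $\Omega(\epsilon t_k^2)$. Their
lifts are then at distance $\Omega(\sqrt\epsilon\,t_k)$.

Cut each lift into $K$ segments and round their ends. For $k\ge2\kappa$ this gives
$21>e^3$ skeletons with pairwise distances at least $6\varphi t_k^2$. Let $i$ be
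the floor of their minimum value divided by $\varphi t_k$. No member of
$\A(c,i,3)$ is at distance less than $3\varphi t_k^2$ from two of them, so
$|\A(c,i,3)|\ge21$ by maximality. Hence $V(c)$ exceeds their minimum value by at
least $\varphi t_k$.

Each perturbation increases the squared speed by at most $v_0^2/J$. Starting from
speed $v_0$, we can therefore repeat the construction through $\Omega(J/\kappa)$
levels. This gives a type with $V(c)/t_k=\Omega(J/(\kappa r))$. By
Theorem~\ref{th:pack}(i),
$\Gamma=\Omega(J^2/(\kappa^2r))=\Omega(J^{7/4}/\log^2J)$.
\end{proof}

\section{Concluding Remarks}

The characterization has three limitations. It loses powers of $\log\log n$, and
we have not tried to minimize them. It has an additive term $\log\Phi$, which
matters when the aspect ratio is superpolynomial. Finally, the lower bound depends
on decomposability. This hypothesis enters only through \eqref{eq:noise2}, which
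says that random Lipschitz tasks can distinguish nearby walks. In spaces with
strong concentration of measure such tasks are weaker, and a different functional
may be needed.

It would also be interesting to know whether the randomized $k$-server ratio of a
space is governed in the same way by the largest value of $\Gamma$ on its subspaces
with $k+1$ points.

\end{document}
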